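\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\OM}{\Omega\mathcal{M}}
\newcommand{\hyp}{\mathrm{hyp}}
\newcommand{\mon}{\mathrm{mon}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\ord}{ord}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Teichm\"uller curves in hyperelliptic components]{Classification of Teichm\"uller curves in hyperelliptic components with trace field of degree at least three}
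\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every Teichm\"uller curve in a hyperelliptic component whose trace field has degree at least three is generated by a translation cover of a regular polygon surface. We also prove that the heptagon and the $12$-gon generate the only non-arithmetic Teichm\"uller curves in $\Omega\mathcal M_3(4)^{\mathrm{hyp}}$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

A translation surface $(X,\omega)$ of genus $g$ with closed $\mathrm{GL}^+(2,\R)$-orbit generates a Teichm\"uller curve $C$. The traces of its Veech group generate the trace field $K$, whose degree lies between $1$ and $g$. The curve is \emph{arithmetic} if $K=\Q$ and \emph{algebraically primitive} if $[K:\Q]=g$. It is \emph{geometrically primitive} if $(X,\omega)$ is not a translation cover of a surface of smaller genus. Translation covers preserve the trace field \cite{KS}, so algebraic primitivity implies geometric primitivity.

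This paper concerns the hyperelliptic components $\OM_g(2g-2)^{\hyp}$ and $\OM_g(g-1,g-1)^{\hyp}$. The basic examples in them are due to Veech \cite{Vee89,Vee92}. For $k\ge5$, let $\Pi_k$ be the form $du/y$ on the curve
\[
 y^2=u^k-1\quad(k\text{ odd}),\qquad\qquad y^2=u(u^{k/2}-1)\quad(k\text{ even}).
\]
This is the double regular $k$-gon for odd $k$, and the regular $k$-gon with opposite sides glued for even $k$. Its trace field is $\Q(\cos(2\pi/k))$, of degree $\varphi(k)/2$. The surfaces $\Pi_{2g+1}$ and $\Pi_{4g}$ lie in $\OM_g(2g-2)^{\hyp}$, and $\Pi_{4g+2}$ lies in $\OM_g(g-1,g-1)^{\hyp}$.

The primitive curves of genus two are known \cite{Cal,McM03,McM05,McM06}. In higher genus, the first results were finiteness theorems, due to M\"oller \cite{Mol08}, Bainbridge--Habegger--M\"oller \cite{BHM}, Matheus--Wright \cite{MW} and Nguyen--Wright \cite{NW}. Eskin--Filip--Wright \cite{EFW} showed that each genus has finitely many curves with $[K:\Q]\ge3$. Using their work, Apisa \cite{Ap18,Ap19} showed that each hyperelliptic component with $g\ge3$ has finitely many geometrically primitive curves. Classifications in these components have so far assumed algebraic primitivity. Under that assumption, Winsor \cite{Win} treated $\OM_3(2,2)^{\hyp}$, and Lee treated $\OM_g(g-1,g-1)^{\hyp}$ for $g\ge3$ \cite{Lee1} and $\OM_g(2g-2)^{\hyp}$ for $g\ge5$ \cite{Lee2}. We replace the assumption $[K:\Q]=g$ by $[K:\Q]\ge3$, in both components and in every genus.

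\begin{theorem}\label{thm:main}
Let $C$ be a Teichm\"uller curve in $\OM_g(2g-2)^{\hyp}$ or $\OM_g(g-1,g-1)^{\hyp}$, with $g\ge3$. Then $[K:\Q]\ge3$ if and only if $C$ is generated by a translation cover of some $\Pi_k$ with $\varphi(k)\ge6$. If such a curve is geometrically primitive, it is generated by $\Pi_{2g+1}$, $\Pi_{4g}$ or $\Pi_{4g+2}$.
\end{theorem}

This recovers the classifications of \cite{Win,Lee1,Lee2} and settles the two cases left open there, $\OM_3(4)^{\hyp}$ and $\OM_4(6)^{\hyp}$. The answer in the first case was conjectured by Bainbridge--M\"oller \cite[Example~14.4]{BM}.

\begin{corollary}\label{cor:algprim}
For every $g\ge3$, the algebraically primitive Teichm\"uller curves in the hyperelliptic components of genus $g$ are those generated by $\Pi_{2g+1}$ and $\Pi_{4g+2}$ when $2g+1$ is prime, and by $\Pi_{4g}$ when $g$ is a power of two.
\end{corollary}

In the minimal component of genus three, the method needs no hypothesis on the degree.

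\begin{theorem}\label{thm:H4}
The component $\OM_3(4)^{\hyp}$ contains exactly two non-arithmetic Teichm\"uller curves. They are generated by $\Pi_7$ and $\Pi_{12}$.
\end{theorem}

One would like to know that every geometrically primitive curve in a hyperelliptic component with $g\ge3$ comes from a regular polygon. Theorem~\ref{thm:main} reduces this to quadratic trace fields. We do not settle the quadratic case outside $\OM_3(4)^{\hyp}$.

\subsection{Strategy of proof}

As in \cite{BHM,Lee1,Lee2}, the starting point is the Harder--Narasimhan filtration of the Hodge bundle, computed by Yu--Zuo \cite{YZ}. Those papers exploit it at the cusps. We combine it instead with differential equations along the Teichm\"uller disk. These come from applying a Picard--Fuchs operator to an abelian integral, an idea that goes back to Manin \cite{Man}. That Veech's curves have equations in terms of Chebyshev polynomials is well known; see \cite{Loc,BoM}.

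\begin{itemize}
\item In Section~\ref{sec:HN}, we attach a quadratic form on the total space of the family to each Galois conjugate of $\omega$, and prove that these forms are proportional.
\item In Section~\ref{sec:equations}, we find a coordinate $u$ in which the eigenforms are fixed polynomial multiples of $\omega$, and derive two wave equations.
\item In Section~\ref{sec:chebyshev}, we solve these equations.
\item In Section~\ref{sec:polygons}, we identify the solutions with covers of regular polygons and prove the results above.
\end{itemize}

\subsection{Teichm\"uller disks in hyperelliptic components}

Fix a Teichm\"uller curve $C$ in a hyperelliptic component of genus $g\ge3$. Put $n=2g+1$ if $\omega$ has one zero, and $n=2g+2$ if it has two. The Teichm\"uller disk is a holomorphic family $(X_\tau,\omega_\tau)$, $\tau\in\HH$, in which every absolute or relative period has the form $a+b\tau$ with constants $a,b$. Placing the zeros over $x=\infty$, we write
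\[
 X_\tau:\ y^2=P(x,\tau)=\prod_{i=1}^n\bigl(x-x_i(\tau)\bigr),\qquad
 \omega=\frac{dx}{y},\qquad \sum_i x_i=0,\qquad v_i=\frac{dx_i}{d\tau}.
\]
We replace $C$ by a finite unramified cover over which the family exists and has unipotent monodromy at the cusps. Let $\overline C$ be its compactification, and let $\cL$ be the line bundle on $\overline C$ spanned by $\omega$. The following results are due to M\"oller; see \cite{Mol06a} for (1) and (2), and \cite[Theorem~3.3]{Mol06b} for (3).

\begin{proposition}\label{prop:moller}\leavevmode
\begin{enumerate}
\item There is an orthogonal decomposition of polarized variations of Hodge structure
\[
 H^1(X_\tau,\R)=\bigoplus_{\sigma:K\to\R}\W_\sigma\ \oplus\ \mathbb M .
\]
Here $\W_{\mathrm{id}}$ is spanned by $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$, and the $\W_\sigma$ are its Galois conjugates.
\item We have $2\deg\cL=\deg\Omega^1_{\overline C}(\log\mathrm{cusps})>0$.
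\item The difference of two zeros of $\omega$ is torsion in the quotient of $\operatorname{Jac}(X_\tau)$ determined by $\bigoplus_\sigma\W_\sigma$.
\end{enumerate}
\end{proposition}

Let $\W$ be a real subvariation of rank two orthogonal to $\W_{\mathrm{id}}$. We call $\W$ \emph{admissible} if $\omega$ has one zero, or if the integral of a form in $\W^{1,0}$ between the two zeros is a linear combination of its periods with coefficients independent of $\tau$. By (3), every $\W_\sigma$ with $\sigma\ne\mathrm{id}$ is admissible. All our results will follow from the next statement.

\begin{theorem}\label{thm:two}
Suppose that there are two mutually orthogonal admissible subvariations, at least one of which is a Galois conjugate $\W_\sigma$. Then $C$ is generated by a translation cover of some $\Pi_k$.
\end{theorem}

We work under the hypothesis of Theorem~\ref{thm:two} until its proof is complete.

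\section{Consequences of the Harder--Narasimhan filtration}\label{sec:HN}

\subsection{Levels}
Let $V_j$ be the subbundle of the Hodge bundle spanned by the forms $x^k\omega$ with $k<j$, extended to $\overline C$. By \cite[Proposition~5.5 and Theorem~5.6]{YZ}, the $V_j$ form the Harder--Narasimhan filtration, and
\begin{equation}\label{eq:slopes}
 \deg(V_{j+1}/V_j)=\Bigl(1-\frac{2j}{n-2}\Bigr)\deg\cL,\qquad 0\le j\le g-1.
\end{equation}

\begin{proposition}\label{prop:level}
Let $\W$ be admissible.
\begin{enumerate}
\item There is an integer $1\le j\le g-1$, the \emph{level} of $\W$, such that $\W^{1,0}$ is spanned by $Q^{\mon}\omega$, where $Q^{\mon}$ is monic of degree $j$ in $x$ with coefficients holomorphic on $\HH$. The forms $x^k\omega$ with $k<j$ are orthogonal to $\W$. Orthogonal subvariations have different levels.
\item The Wronskian $D(\tau)$ of a basis of periods of $Q^{\mon}\omega$ is not identically zero. If $\W=\W_\sigma$, then $D$ has infinitely many zeros in $\HH$.
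\end{enumerate}
\end{proposition}

\begin{proof}
The Hodge bundle is the direct sum of $L=\W^{1,0}$ and $(\W^\perp)^{1,0}$, and the Harder--Narasimhan filtration is compatible with direct sums \cite[Lemma~4.4]{BHM}. Hence there is a $j$ with $V_{j+1}=L\oplus V_j$ and $V_j=V_{j+1}\cap\W^\perp$. Thus a subvariation orthogonal to $\W$ cannot have level $j$. Applied to $\W_{\mathrm{id}}$, this gives $j\ge1$ and proves (1).

By \eqref{eq:slopes}, $0<\deg L<\deg\cL$. The function $D$ represents the Kodaira--Spencer map $L\to L^{-1}\otimes\Omega^1_{\overline C}(\log\mathrm{cusps})$. This map is nonzero, since otherwise $L$ would be flat of degree zero. By Proposition~\ref{prop:moller}(2), it has $2\deg\cL-2\deg L>0$ zeros. For $\W_\sigma$, the monodromy at each cusp is a nontrivial unipotent, so no zero is at a cusp. Each zero on $C$ has infinitely many lifts to $\HH$.
\end{proof}

Call our two subvariations $\W_1$ and $\W_2$, with levels $j_1<j_2$. For one of them that is a Galois conjugate, fix a zero $\tau_0\in\HH$ of its Wronskian, of order $\nu$. Let $\F$ be the algebraically closed field of convergent Puiseux series in $\tau-\tau_0$. Our computations involve finitely many nonzero elements of $\F$. We view them as nonvanishing holomorphic functions on a small disk close to $\tau_0$.

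For $\W\in\{\W_1,\W_2\}$, put $Q=D^{-1/2}Q^{\mon}\in\F[x]$. The periods of $Q\omega$ have constant Wronskian, so they span the solutions of an equation
\begin{equation}\label{eq:PF}
 \pi_{\tau\tau}=\rho\,\pi,
\end{equation}
with $\rho$ meromorphic on $\HH$. We add an index $1$ or $2$ to such objects when needed.

\subsection{Hessians of abelian integrals}
Let $z$ and $Z$ be the integrals of $\omega$ and $Q\omega$ from the Weierstrass point over $x_1$. Two branches of $z$ differ by an affine change of $(z,\tau)$. So every function $F$ on the family has a well-defined Hessian in the coordinates $(z,\tau)$. Write $d^2F=F_{xx}dx^2+2F_{x\tau}dx\,d\tau+F_{\tau\tau}d\tau^2$ and $\Xi=F_x/z_x$. Then
\begin{equation}\label{eq:hess}
 \Hess F=d^2F-\Xi\,d^2z=z_x\Xi_x\,dx^2+2z_x\Xi_\tau\,dx\,d\tau+(F_{\tau\tau}-\Xi z_{\tau\tau})\,d\tau^2 .
\end{equation}
The same formula holds with any other fiber coordinate in place of $x$. We define
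\[
 S=\Hess Z-\rho Z\,d\tau^2 .
\]

\begin{lemma}\label{lem:S}
We have
\begin{equation}\label{eq:d2z}
 d^2z=-\frac1{2y}\sum_i\frac{(dx-v_i\,d\tau)^2}{x-x_i},\qquad
 S=\frac{Q_x\,dx^2+2Q_\tau\,dx\,d\tau+M\,d\tau^2}{y},
\end{equation}
where $M\in\F[x]$ has degree at most $j+1$. Moreover,
\begin{equation}\label{eq:roots}
 Q_x(x_i)v_i^2+2Q_\tau(x_i)v_i+M(x_i)=0,\qquad 1\le i\le n.
\end{equation}
\end{lemma}

\begin{proof}
An integral between two Weierstrass points is half a period. If $\omega$ has two zeros, an integral from a Weierstrass point to a zero is half an integral between the zeros. Hence the values of $z$ at these points are affine in $\tau$, and by admissibility the values of $Z$ solve \eqref{eq:PF}. The functions $z_{\tau\tau}$ and $Z_{\tau\tau}-\rho Z$ are single-valued and odd under the hyperelliptic involution.

Near $x_i$, the function $Z-Z(x_i)$ is a series in odd powers of $(x-x_i)^{1/2}$, with first coefficient $2Q(x_i)/\sqrt{P_x(x_i)}$. So $y(Z_{\tau\tau}-\rho Z)$ is a rational function of $x$ with at most a simple pole at $x_i$, of residue $-\frac12Q(x_i)v_i^2$. The same holds for $yz_{\tau\tau}$, with $Q$ replaced by $1$. At infinity,
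\[
 z-z(\infty)=\tfrac{2}{2-n}x^{1-n/2}+O(x^{-1-n/2}),\qquad Z-Z(\infty)=O(x^{j+1-n/2}).
\]
Thus $yz_{\tau\tau}=O(1/x)$, which gives the $d\tau^2$ term of $d^2z$. The other two terms follow from $z_x=1/y$. We also see that $M=y(Z_{\tau\tau}-\rho Z-Qz_{\tau\tau})$ is a polynomial of degree at most $j+1$, and \eqref{eq:hess} gives the formula for $S$. Finally,
\[
 (M/y)_x=(Q_{\tau\tau}-\rho Q)/y+2Q_\tau z_{x\tau}-Q_xz_{\tau\tau}.
\]
Comparing the coefficients of $(x-x_i)^{-3/2}$ proves \eqref{eq:roots}.
\end{proof}

\subsection{Apolarity}
Two forms $a\,dx^2+2b\,dx\,d\tau+c\,d\tau^2$ and $a^*dx^2+2b^*dx\,d\tau+c^*d\tau^2$ are \emph{apolar} if $ac^*-2bb^*+ca^*=0$. This condition does not depend on the coordinates.

Let $\gamma_1,\gamma_2$ be cycles avoiding $\infty$ and the Weierstrass points, whose classes form a basis of the Poincar\'e dual of $\W$. For $\gamma\in\{\gamma_1,\gamma_2\}$ and large $x$, set
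\[
 \Psi_\gamma=\oint_\gamma\log\Bigl(1-\frac{\xi}{x}\Bigr)\frac{d\xi}{y(\xi)},\qquad
 \Xi_\gamma=y\,\partial_x\Psi_\gamma,\qquad H_\gamma=\Hess\Psi_\gamma .
\]
By Proposition~\ref{prop:level}(1),
\begin{equation}\label{eq:decay}
 \Psi_\gamma=-\frac{\varpi_\gamma}{j}\,x^{-j}+O(x^{-j-1}),\qquad \varpi_\gamma=\oint_\gamma Q^{\mon}\omega .
\end{equation}

\begin{lemma}\label{lem:H}
With $\ell_{\gamma,i}=\oint_\gamma\omega/(x-x_i)$, we have
\[
 H_\gamma=-\frac12\sum_i\ell_{\gamma,i}\,\frac{(dx-v_i\,d\tau)^2}{x-x_i}.
\]
\end{lemma}

\begin{proof}
Put $\Phi=\partial_x\Psi_\gamma=\oint_\gamma d\xi/((x-\xi)y(\xi))$. Integration by parts shows that each coefficient of $d^2\Psi_\gamma$ is the integral over $\gamma$ of the corresponding coefficient of $d^2z$ against $d\xi/(x-\xi)$. By partial fractions,
\[
 \oint_\gamma\frac{d\xi}{(x-\xi)(\xi-x_i)y(\xi)}=\frac{\Phi+\ell_{\gamma,i}}{x-x_i}.
\]
Now use \eqref{eq:d2z}. The terms containing $\Phi$ add up to $\Xi_\gamma\,d^2z$, which is subtracted in \eqref{eq:hess}.
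\end{proof}

\begin{proposition}\label{prop:apolar}
The forms $S_1$ and $S_2$ are proportional. They are apolar to the forms $H_\gamma$ attached to either subvariation.
\end{proposition}

\begin{proof}
Take $H_\gamma$ from a subvariation of level $j$, and $S$ from one of level $j'\le j$. By Lemma~\ref{lem:H}, the apolarity pairing of $yS$ with $H_\gamma$ is
\[
 -\frac12\sum_i\ell_{\gamma,i}\,\frac{Q_x(x)v_i^2+2Q_\tau(x)v_i+M(x)}{x-x_i}.
\]
This is a polynomial by \eqref{eq:roots}. On the other hand, \eqref{eq:hess} and \eqref{eq:decay} show that the coefficients $a,b,c$ of $H_\gamma$ satisfy
\[
 a\sim\bigl(\tfrac n2-j-1\bigr)\varpi_\gamma\,x^{-j-2},\qquad
 b\sim(\varpi_\gamma)_\tau\,x^{-j-1},\qquad c=O(x^{-j}).
\]
So the pairing is $O(x^{j'-j-1})$, and it vanishes.

Since $D\ne0$ and $j+1<n/2$, these asymptotics also show that $H_{\gamma_1}$ and $H_{\gamma_2}$ are linearly independent. Both $S_1$ and $S_2$ are apolar to the two independent forms attached to $\W_2$, so they are proportional. The forms attached to $\W_1$ are apolar to $S_1$, hence also to $S_2$.
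\end{proof}

The integral $Z$ can be recovered from the functions $\Xi_\gamma$.

\begin{lemma}\label{lem:pi}
Let $(\pi_1,\pi_2)$ be a suitable nonzero constant multiple of $(\oint_{\gamma_2}Q\omega,-\oint_{\gamma_1}Q\omega)$. Then
\begin{equation}\label{eq:Hsum}
 H\coloneqq\pi_1H_{\gamma_1}+\pi_2H_{\gamma_2}=\frac{Q\,dx^2-2E\,dx\,d\tau+E^*d\tau^2}{P},
\end{equation}
where $E,E^*\in\F[x]$ and $E(x_i)=Q(x_i)v_i$. Moreover, $\pi_1\Xi_{\gamma_1}+\pi_2\Xi_{\gamma_2}-Z$ depends only on $\tau$ and solves \eqref{eq:PF}.
\end{lemma}

\begin{proof}
Up to a constant, $\pi_1\gamma_1+\pi_2\gamma_2$ is Poincar\'e dual to $Q\omega$. The only pole of $\omega/(x-x_i)$ is at the Weierstrass point over $x_i$, and $Z\omega/(x-x_i)$ has residue $4Q(x_i)/P_x(x_i)$ there. By the bilinear relations, we can choose the constant so that $\pi_1\ell_{\gamma_1,i}+\pi_2\ell_{\gamma_2,i}=-2Q(x_i)/P_x(x_i)$ for all $i$ and $\tau$. Lemma~\ref{lem:H} and Lagrange interpolation give \eqref{eq:Hsum}.

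By \eqref{eq:hess} and \eqref{eq:Hsum}, the $x$-derivative of $\pi_1\Xi_{\gamma_1}+\pi_2\Xi_{\gamma_2}$ is $Q/y=Z_x$. Also
\[
 d\Xi_\gamma=-\frac y2\sum_i\ell_{\gamma,i}\,\frac{dx-v_i\,d\tau}{x-x_i}.
\]
This form is holomorphic along the Weierstrass section over $x_1(\tau)$ and restricts to zero on it. So the continuation of $\Xi_\gamma$ is constant on that section. Evaluating there proves the last claim.
\end{proof}

Adding a solution of \eqref{eq:PF} to $Z$ does not change $S$. From now on we take $Z=\pi_1\Xi_{\gamma_1}+\pi_2\Xi_{\gamma_2}$.

\section{Differential equations along the Teichm\"uller disk}\label{sec:equations}

In this section, we find a fiber coordinate in which the variables separate.

\begin{theorem}\label{thm:separation}
There is a polynomial $u=f(x,\tau)\in\F[x]$ with $Q_1,Q_2\in\C[u]$ such that, in the coordinates $(u,\tau)$,
\[
 z_{\tau\tau}=A(\tau)\bigl((\Delta_0z_u)_u+\Theta_0z_u\bigr),\qquad \Delta_0=u^2-4\epsilon,\qquad \epsilon\in\{0,1\}.
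\]
Here $\Theta_0\in\C[u]$ has degree one and leading coefficient $-1-2m/\nu$, where $m$ is the degree in $u$ of the polynomial $Q$ of the subvariation used to define $\tau_0$.
\end{theorem}

\subsection{The coordinate \texorpdfstring{$u$}{u}}
By Proposition~\ref{prop:apolar} and \eqref{eq:d2z}, the derivation
\[
 \partial=\partial_\tau-\frac{Q_\tau}{Q_x}\,\partial_x
\]
of $\F(x)$ is the same for $Q=Q_1$ and $Q=Q_2$. It kills both polynomials.

\begin{lemma}\label{lem:u}
The kernel of $\partial$ is $\C(u)$ for some polynomial $u=f(x,\tau)\in\F[x]$.
\end{lemma}

\begin{proof}
The kernel $\mathcal C$ is the field of constants of $(\F(x),\partial)$, so it is linearly disjoint from the differential subfield $\F$ over $\C$. Hence $[\mathcal C:\C(Q_1)]\le j_1$, and $\mathcal C$ is the function field of a complex curve. By L\"uroth's theorem this curve becomes rational over $\F$, so it is rational. The function $Q_1$ has a single pole on the $x$-line, hence a single pole on this curve. Choose a coordinate $u$ with its pole there. Then $u$ has no finite pole on the $x$-line.
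\end{proof}

A rational function of $u$ that is polynomial in $x$ is polynomial in $u$. In particular $Q_1,Q_2\in\C[u]$. Put $d=\deg_xf$, $m_a=j_a/d$ and $N=(n-2)/d$. Then
\begin{equation}\label{eq:N}
 1\le m_1<m_2<N/2,\qquad N>4.
\end{equation}
From now on, \emph{primes and dots denote derivatives in the coordinates $(u,\tau)$}. The symbols $f_x$ and $f_\tau$ still refer to $(x,\tau)$. Set
\[
 \psi=z',\qquad p=\psi^2=\frac1{Pf_x^2},\qquad \Gamma=\ddot Z-\rho Z .
\]
Since $Z'=Q\psi$ and $\dot Q=0$, formula \eqref{eq:hess} gives $S=\psi Q'du^2+(\Gamma-Q\ddot z)d\tau^2$. So $S_1$ and $S_2$ are multiples of one form $du^2-\Delta\,d\tau^2$. Define $\Theta$ and the operator $\cB$ by
\begin{equation}\label{eq:wavez}
 \cB F=(\Delta F)'+\Theta F,\qquad \ddot z=\cB\psi .
\end{equation}
Then, for each of the two subvariations,
\begin{equation}\label{eq:Gamma}
 \Gamma=Q\,\cB\psi-\Delta Q'\psi .
\end{equation}
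Differentiating in $u$ and using $\Gamma'=Q(\ddot\psi-\rho\psi)$, we obtain
\begin{equation}\label{eq:ODE}
 \Delta Q''-\Theta Q'=\rho\,Q .
\end{equation}
The polynomial $Y=Q_1'Q_2''-Q_1''Q_2'$ has degree $m_1+m_2-3$, and Cramer's rule gives
\begin{equation}\label{eq:cramer}
 \Delta=\frac{\rho_2Q_2Q_1'-\rho_1Q_1Q_2'}{Y},\qquad
 \Theta=\frac{\rho_2Q_2Q_1''-\rho_1Q_1Q_2''}{Y}.
\end{equation}
Thus $\Delta,\Theta\in\F(u)$. At infinity $\Delta=Au^2+O(u)$ and $\Theta=Bu+O(1)$, where
\begin{equation}\label{eq:rho}
 \rho_a=m_a\bigl((m_a-1)A-B\bigr),\qquad a=1,2.
\end{equation}

\begin{lemma}\label{lem:A}
The functions $A$ and $B$ are meromorphic on $\HH$, and $A$ has infinitely many poles. As $\tau\to\tau_0$,
\[
 A\sim\Bigl(\frac{\nu}{2m}\Bigr)^2(\tau-\tau_0)^{-2},\qquad \frac BA\to-1-\frac{2m}{\nu}.
\]
\end{lemma}

\begin{proof}
We use the subvariation that defines $\tau_0$. At infinity, $D^{-1/2}x^j$ is asymptotic to a constant multiple of $u^m$. Hence $\psi$ is asymptotic to a constant multiple of $\zeta u^{-N/2-1}$, where $\zeta=D^{-N/(4m)}$. The leading terms of $\ddot\psi=(\cB\psi)'$ give
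\[
 \ddot\zeta/\zeta=\tfrac N2\bigl((\tfrac N2-1)A-B\bigr).
\]
Since $m\ne N/2$, this equation and \eqref{eq:rho} express $A$ and $B$ through $\ddot\zeta/\zeta$ and $\rho$, which are meromorphic on $\HH$. Some period of $Q^{\mon}\omega$ is nonzero at $\tau_0$. Therefore
\[
 \rho\sim\frac\nu2\Bigl(\frac\nu2+1\Bigr)(\tau-\tau_0)^{-2},\qquad
 \frac{\ddot\zeta}{\zeta}\sim\frac{N\nu}{4m}\Bigl(\frac{N\nu}{4m}+1\Bigr)(\tau-\tau_0)^{-2}.
\]
Solving for $A$ and $B$ gives the stated asymptotics. The same computation gives a pole of $A$ at every zero of $D$, and there are infinitely many by Proposition~\ref{prop:level}.
\end{proof}

\subsection{Two linear equations for \texorpdfstring{$p$}{p}}
Substitute $dx=(du-f_\tau d\tau)/f_x$ in \eqref{eq:Hsum}. Since $H$ is apolar to $du^2-\Delta\,d\tau^2$, we get
\begin{equation}\label{eq:G}
 H=Q\,(p\,du^2+2G\,du\,d\tau+\Delta p\,d\tau^2),\qquad G=-f_\tau p-\frac{E}{QPf_x}\in\F(x).
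\end{equation}
The coefficient of $d\tau^2$ shows that $Q\Delta=Qf_\tau^2+2Ef_\tau f_x+E^*f_x^2$. Hence
\begin{equation}\label{eq:QDelta}
 Q\Delta\in\F[u].
\end{equation}

\begin{proposition}\label{prop:linear}
For $a=1,2$, we have
\begin{align}
 \dot G_a&=\Delta p'+\bigl(\tfrac32\Delta'+\Theta\bigr)p,\label{eq:first}\\
 \cB G_a&=\Delta\dot p+\tfrac12\dot\Delta p-c_a/Q_a^2,\label{eq:second}
\end{align}
where $c_a$ is a nonzero constant multiple of $(2m_a-1)A-B$.
\end{proposition}

\begin{proof}
We drop the index $a$. By \eqref{eq:hess}, the apolarity of $H_\gamma$ to $du^2-\Delta\,d\tau^2$ reads
\[
 \ddot\Psi_\gamma-\Xi_\gamma\ddot z=\Delta(\Psi_\gamma''-\Xi_\gamma\psi'),\qquad\text{that is,}\qquad \ddot\Psi_\gamma=\cB\Psi_\gamma'.
\]
So $\Psi'_\gamma=\psi\,\Xi_\gamma$ solves $\ddot F=(\cB F)'$. By Lemma~\ref{lem:pi}, \eqref{eq:hess} and \eqref{eq:G},
\[
 F_1\coloneqq\pi_1\Psi'_{\gamma_1}+\pi_2\Psi'_{\gamma_2}=\psi Z,\qquad
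 F_2\coloneqq\dot\pi_1\Psi'_{\gamma_1}+\dot\pi_2\Psi'_{\gamma_2}=\psi\dot Z-QG .
\]
Since $\pi_1,\pi_2$ solve \eqref{eq:PF}, these functions satisfy
\[
 \ddot F_1-2\dot F_2+\rho F_1=(\cB F_1)',\qquad
 \ddot F_2-2\rho\dot F_1-\dot\rho F_1+\rho F_2=(\cB F_2)'.
\]
Put $\cG F=Q\,\cB F-\Delta Q'F=Q^2\cB(F/Q)$. By \eqref{eq:ODE}, $(\cG F)'=Q\bigl((\cB F)'-\rho F\bigr)$. Multiplying the two equations by $Q$ therefore gives
\begin{equation}\label{eq:F12}
 2Q\dot F_2=Q\ddot F_1-(\cG F_1)',\qquad
 (\cG F_2)'=Q(\ddot F_2-2\rho\dot F_1-\dot\rho F_1).
\end{equation}
Note that $QF_1=(\tfrac12Z^2)'$. By \eqref{eq:Gamma} we have $\cG\psi=\Gamma$, and so
\begin{equation}\label{eq:GF}
 \cG F_1=Z\Gamma+\Delta Q^2p,\qquad
 \cG F_2=\dot Z\Gamma+\tfrac12\Delta Q^2\dot p-Q^2\cB G .
\end{equation}

In the first equation of \eqref{eq:F12}, the left side is $2\dot Z\dot Z'+2Z'\ddot Z-2Q^2\dot G$, and $Q\ddot F_1=(\dot Z^2+Z\ddot Z)'$. Hence
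\[
 2Q^2\dot G=2Z'\Gamma+(\Delta Q^2p)'=Q^2\bigl(2\psi\,\cB\psi+(\Delta p)'\bigr),
\]
which is \eqref{eq:first}.

Next, use the first equation of \eqref{eq:F12} to eliminate $\ddot F_2$ from the second. It follows that
\[
 c\coloneqq\cG F_2+\tfrac12\partial_\tau(\cG F_1)-\tfrac14\bigl(\partial_\tau^3-4\rho\,\partial_\tau-2\dot\rho\bigr)Z^2
\]
does not depend on $u$, where $\partial_\tau$ is taken at fixed $u$. We have
\[
 \tfrac14\bigl(\partial_\tau^3-4\rho\,\partial_\tau-2\dot\rho\bigr)Z^2=\tfrac12Z\dot\Gamma+\tfrac32\dot Z\Gamma .
\]
By \eqref{eq:GF}, all terms containing $\Gamma$ cancel, and $c=Q^2(\Delta\dot p+\frac12\dot\Delta p-\cB G)$. This is \eqref{eq:second}.

We compute $c$ at infinity. The sum $\dot\pi_1\varpi_{\gamma_1}+\dot\pi_2\varpi_{\gamma_2}$ is a nonzero constant times $D^{1/2}$. So \eqref{eq:decay} shows that $F_2$ is asymptotic to a nonzero constant times $Q'/Q^2$. By \eqref{eq:N}, the term $\psi\dot Z=O(u^{-N/2-1})$ is of smaller order. Hence $G$ is asymptotic to a nonzero constant times $u^{-2m_a-1}$. Since $p=O(u^{-N-2})$, we get $c=-\lim_{u\to\infty}Q^2\cB G$, which has the stated form.
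\end{proof}

\subsection{Separation of variables}

\begin{proposition}\label{prop:dependent}
The functions $\rho_1$ and $\rho_2$ are linearly dependent over $\C$.
\end{proposition}

\begin{proof}
Put $J=G_1-G_2$. By \eqref{eq:first} we have $\dot J=0$, so $J\in\C(u)$. Let $I=Q_1Q_2J$. By \eqref{eq:G} and Lemma~\ref{lem:pi}, $If_x=(Q_1E_2-Q_2E_1)/P$ is a polynomial in $x$. A finite pole of $I\,du$ would pull back to a finite pole, so $I\in\C[u]$. By \eqref{eq:second},
\begin{equation}\label{eq:J}
 \cB J=c_2/Q_2^2-c_1/Q_1^2 .
\end{equation}

Suppose that $\rho_1,\rho_2$ are independent. By \eqref{eq:cramer} and \eqref{eq:rho}, both sides of \eqref{eq:J} are linear forms in $\rho_1,\rho_2$ with coefficients in $\C(u)$. So the coefficients of $\rho_2$ agree:
\begin{equation}\label{eq:J2}
 \Bigl(\frac{IQ_1'}{Q_1Y}\Bigr)'+\frac{IQ_1''}{Q_1Y}=\frac{k_2}{Q_2^2}-\frac{k_1}{Q_1^2},\qquad k_1,k_2\in\C.
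\end{equation}
For $(\rho_1,\rho_2)=(0,1)$, equation \eqref{eq:rho} gives $B=(m_1-1)A$ and $A\ne0$. Thus $k_2$ is a nonzero multiple of $2m_2-m_1$, and $k_2\ne0$.

Since $m_2>m_1$, there is a point at which the orders $e_a=\ord Q_a$ satisfy $e_2>e_1$. The right side of \eqref{eq:J2} has a pole of order $2e_2$ there. If $e_1\ge1$, then $\ord Y=e_1+e_2-3$, so the left side has a pole of order at most $e_1+e_2-1$. If $e_1=0$, we use that $Q_1^2Q_2'/Y$ is a polynomial, by \eqref{eq:QDelta} and the independence of $\rho_1,\rho_2$. Then $\ord Y\le e_2-1$, so the left side has a pole of order at most $e_2$. Both cases are impossible.
\end{proof}

Since $A\ne0$, it follows that
\[
 \Delta=A\Delta_0,\qquad \Theta=A\Theta_0,\qquad \Delta_0,\Theta_0\in\C(u),
\]
and that $c_a/A$ is constant. Write $\cB=A\cB_0$ and introduce
\[
 \kappa=\sqrt A,\qquad s=\int\kappa\,d\tau,\qquad q=\kappa p .
\]
Equations \eqref{eq:first} and \eqref{eq:second} become
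\[
 G_s=\Delta_0q'+\bigl(\tfrac32\Delta_0'+\Theta_0\bigr)q,\qquad
 \Delta_0q_s=\cB_0G+\frac{\mathrm{const}}{Q^2}.
\]
Eliminating $G$, we obtain
\begin{equation}\label{eq:waveq}
 \Delta_0\,q_{ss}=\cB_0\Bigl(\Delta_0q'+\bigl(\tfrac32\Delta_0'+\Theta_0\bigr)q\Bigr).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:separation}]
We show that $\Delta_0$ and $\Theta_0$ have no finite poles. Fix $u_0\in\C$ and a point of $X_\tau$ over it, and put $\xi=u-u_0$. The form $\omega$ does not vanish at this point. So $z$ is a Puiseux series in $\xi$ with $\ddot z$ bounded, and $\psi$ has a leading exponent $r$ with $-1<r\le0$. By \eqref{eq:wavez},
\[
 \Theta_0=-(\Delta_0\psi)'/\psi+O(1).
\]
Write $\Delta_0\sim b\,\xi^{-k}$ with $b\ne0$. If $k<0$, or if $k=r=0$, then $\Theta_0=o(1/\xi)$, so both functions are regular at $u_0$.

In the remaining cases, $k\ge0$ and $(k,r)\ne(0,0)$. Then $\Theta_0\sim(k-r)b\,\xi^{-k-1}$. Let $q\sim q_0\xi^{2r}$. The right side of \eqref{eq:waveq} has leading term
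\[
 \bigl(r-\tfrac k2\bigr)(r-k-1)\,b^2q_0\,\xi^{2r-2k-2}\ne0,
\]
while the left side is $O(\xi^{2r-k})$. So these cases do not occur.

Hence $\Delta_0$ is a monic quadratic polynomial and $\Theta_0$ is a polynomial of degree at most one. The coefficient of $u$ in $\Theta_0$ is the constant $B/A$, which equals $-1-2m/\nu$ by Lemma~\ref{lem:A}. A constant affine change of $u$ brings $\Delta_0$ to the form $u^2-4\epsilon$.
\end{proof}

\section{Reduction to Chebyshev polynomials}\label{sec:chebyshev}

In this section, we solve \eqref{eq:wavez} and \eqref{eq:waveq} simultaneously. The first is linear in $\psi$ and the second is linear in $\psi^2$, which leaves very few solutions. Let $T_l$ be the polynomial with $T_l(e^\theta+e^{-\theta})=e^{l\theta}+e^{-l\theta}$.

\begin{theorem}\label{thm:chebyshev}
After replacing $u$ by $-u$ if necessary, we have
\[
 Pf_x^2=\lambda\,R(u)\bigl(T_l(u)-t\bigr)
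\]
in $\F[x]$, where $l\ge5$, $R\in\{1,u+2\}$ and $\lambda,t\in\F^\times$. Moreover, $t\to\infty$ as $\tau\to\tau_0$.
\end{theorem}

\subsection{Normal form of the equations}
Put $u=e^\theta+\epsilon e^{-\theta}$, so that $(du/d\theta)^2=\Delta_0$. We work where $\operatorname{Re}\theta$ is large. Define $R(u)$ by
\begin{equation}\label{eq:R}
 \frac{R'}{R}=\frac{\Theta_0+3u}{\Delta_0},\qquad R\sim u^{\delta},\qquad \delta=2-\frac{2m}{\nu}<2,
\end{equation}
and set
\[
 w=R/\Delta_0,\qquad U=Rq=\kappa w\,z_\theta^2 .
\]
Then
\[
 \cB_0F=w^{-1}\bigl(w\sqrt{\Delta_0}\,F\bigr)_\theta,\qquad
 \Delta_0q'+\bigl(\tfrac32\Delta_0'+\Theta_0\bigr)q=\frac{U_\theta}{w\sqrt{\Delta_0}}.
\]
So \eqref{eq:waveq} and \eqref{eq:wavez} become
\[
 U_{ss}=U_{\theta\theta},\qquad \kappa^{-1}(\kappa z_s)_s=w^{-1}(wz_\theta)_\theta .
\]
Differentiate the second equation in $\theta$ and substitute $z_\theta=(\kappa w)^{-1/2}\sqrt U$. This gives
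\[
 (\sqrt U)_{ss}-(\sqrt U)_{\theta\theta}=\bigl(\alpha(s)-\beta(\theta)\bigr)\sqrt U,\qquad
 \alpha=\frac{(\kappa^{1/2})_{ss}}{\kappa^{1/2}},\qquad
 \beta=\frac{(w^{-1/2})_{\theta\theta}}{w^{-1/2}} .
\]
In terms of $L=\log U$, the two equations are equivalent to
\begin{equation}\label{eq:L}
 L_{ss}-L_{\theta\theta}=L_\theta^2-L_s^2=4(\alpha-\beta).
\end{equation}

Since $w_\theta/w=(\Theta_0+u)/\sqrt{\Delta_0}$, the function $\Delta_0\beta$ is a polynomial in $u$ of degree at most two. Thus $\beta$ is a power series in $e^{-\theta}$, with constant term $\beta_\infty$. If $\beta$ is not constant, its first nonconstant term is a multiple of $e^{-\theta}$ or $e^{-2\theta}$.

The function $p$ is $u^{-N-2}$ times an invertible power series in $u^{-1/d}$. Hence
\begin{equation}\label{eq:expansion}
 L=\log a(s)-l\theta+\sum_{k>0}L_k(s)e^{-k\theta},\qquad l=N+\frac{2m}{\nu}>4,
\end{equation}
where $l$ is rational and $k$ runs through the multiples of $1/d$.

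\begin{lemma}\label{lem:sinh}
After a translation of $s$, we have $a=a_0\sinh ls$ with $a_0\in\C^\times$.
\end{lemma}

\begin{proof}
Put $h=a_s/a$. The constant terms of \eqref{eq:L} give
\begin{equation}\label{eq:h}
 h_s=l^2-h^2=4(\alpha-\beta_\infty).
\end{equation}
So $a_{ss}=l^2a$, and it suffices to show that $h$ is not constant. If it were, $\alpha$ would be constant. With $r=1/\kappa$, we have $\alpha=\frac14\dot r^2-\frac12r\ddot r$, so $\dot\alpha=-\frac12r\,\partial_\tau^3r$. Then $r$ would be a polynomial in $\tau$, and $A=r^{-2}$ would have finitely many poles. This contradicts Lemma~\ref{lem:A}.
\end{proof}

\subsection{Determination of the solution}
For $\mu\in\C$, consider
\begin{align*}
 U_\mu&=\frac{a(s)}{e^{l\theta}+\mu^2e^{-l\theta}-2\mu\cosh ls}
 =\frac{a(s)\,e^{-l\theta}}{(1-\mu e^{l(s-\theta)})(1-\mu e^{-l(s+\theta)})}\\
 &=\frac{a_0}{2}\left(\frac{e^{l(s-\theta)}}{1-\mu e^{l(s-\theta)}}-\frac{e^{-l(s+\theta)}}{1-\mu e^{-l(s+\theta)}}\right).
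\end{align*}
The last expression shows that $(U_\mu)_{ss}=(U_\mu)_{\theta\theta}$. The product formula shows that $(\partial_s^2-\partial_\theta^2)\log U_\mu=h_s$. By \eqref{eq:h}, $\log U_\mu$ therefore solves \eqref{eq:L} with $\beta$ replaced by $\beta_\infty$. Its expansion begins
\[
 \log U_\mu=\log a-l\theta+2\mu\cosh(ls)\,e^{-l\theta}+\cdots.
\]

\begin{proposition}\label{prop:unique}
We have $U=U_\mu$ for some $\mu\in\C$.
\end{proposition}

\begin{proof}
Fix $\mu$ and suppose that $U\ne U_\mu$. Let $k>0$ be the least exponent such that $e^{-k\theta}$ occurs in $L-\log U_\mu$ or in $\beta-\beta_\infty$. Call the two coefficients $\eta(s)$ and $b$. Subtracting the equations \eqref{eq:L} for the two solutions, we get
\begin{equation}\label{eq:modes}
 \eta_{ss}=k^2\eta-4b,\qquad h\eta_s=lk\eta+2b .
\end{equation}
Differentiate the second equation, multiply by $h$, and use \eqref{eq:h} and \eqref{eq:modes}. The result is
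\begin{equation}\label{eq:resonance}
 k(k-l)(h^2-l^2)\,\eta=2b\,(3h^2-l^2+lk),\qquad h^2-l^2=\frac{l^2}{\sinh^2ls}.
\end{equation}

Suppose that $b\ne0$. Since $h$ is not constant, $k\ne l$. Then \eqref{eq:resonance} gives $\eta=b_1+b_2\cosh2ls$ with $b_2\ne0$, and the first equation of \eqref{eq:modes} forces $k=2l>2$. But $b\ne0$ means that $k$ is the exponent of the first nonconstant term of $\beta$, so $k\le2$. Hence $b=0$.

Now $\eta\ne0$, so \eqref{eq:resonance} gives $k=l$. The second equation of \eqref{eq:modes} then shows that $\eta$ is a constant multiple of $\cosh ls$. Thus either $U=U_0$, or we can choose $\mu$ so that $L$ and $\log U_\mu$ agree up to and including the exponent $l$. For that $\mu$, the argument above shows that $U=U_\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chebyshev}]
Since $Pf_x^2=\kappa R/U$, Proposition~\ref{prop:unique} gives
\begin{equation}\label{eq:solution}
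 Pf_x^2=\lambda R\,(T-t),\qquad
 \lambda=\frac\kappa a,\quad T=e^{l\theta}+\mu^2e^{-l\theta},\quad t=2\mu\cosh ls .
\end{equation}
By Lemma~\ref{lem:A}, $\kappa$ is meromorphic at $\tau_0$, with a simple pole of residue $\pm\nu/(2m)$. So $e^{ls}$ is a nonzero rational power of $\tau-\tau_0$ times a unit. In particular $\lambda,t\in\F$.

Suppose that $\mu=0$. Then $RT$ lies in $\F(x)$ and is killed by $\partial$, so $RT\in\C(u)$ by Lemma~\ref{lem:u}. As $\omega=\lambda^{-1/2}du/\sqrt{RT}$, all periods of $\omega$ are constant multiples of $\lambda^{-1/2}$. This is impossible, because they span the affine functions of $\tau$. Hence $\mu\ne0$, and $t\to\infty$ as $\tau\to\tau_0$.

Applying $\partial$ to $Pf_x^2/\lambda=RT-tR$ shows that $R\in\F(x)$, and then $RT\in\F(x)$. Both depend on $u$ alone, so they lie in $\C(u)$. Since $RT-tR$ is polynomial in $x$, and $1,t$ are independent over $\C$, we have $R,RT\in\C[u]$. By \eqref{eq:R}, $R$ has degree at most one. Since $T$ is a rational function of $u$, it is invariant under $\theta\mapsto\theta+2\pi i$. So $l$ is an integer, and $l\ge5$ by \eqref{eq:expansion}.

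If $\epsilon=0$, then $T=u^l+\mu^2u^{-l}$, and $RT$ is not a polynomial. Thus $\epsilon=1$. Invariance under $\theta\mapsto-\theta$ gives $\mu^2=1$, so $T=T_l(u)$. By \eqref{eq:R}, $R$ can vanish only at $\pm2$, so $R\in\{1,u+2,u-2\}$. In the last case we replace $u$ by $-u$ and adjust the signs of $\lambda$ and $t$.
\end{proof}

\section{Identification with the regular polygons}\label{sec:polygons}

It remains to let $\tau$ tend to $\tau_0$.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $\tau\ne\tau_0$ be close to $\tau_0$. By Theorem~\ref{thm:chebyshev}, the formula $(x,y)\mapsto(f,\lambda^{-1/2}f_xy)$ defines a map of degree $d$ from $X_\tau$ to the curve
\[
 y^2=R(u)\bigl(T_l(u)-t\bigr).
\]
It pulls $du/y$ back to a multiple of $\omega_\tau$. As $\tau\to\tau_0$, we have $t\to\infty$. After rescaling $u$ by $t^{1/l}$, and $y$ accordingly, the target curves converge to
\[
 y^2=u^l-1\qquad\text{or}\qquad y^2=u(u^l-1).
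\]
The limit is smooth of genus at least two. The maps do not expand the hyperbolic metrics, so a sequence of them converges to a map of degree $d$ from $X_{\tau_0}$ to the limit curve. This map pulls $du/y$ back to a nonzero multiple of $\omega_{\tau_0}$.

The second limit is $\Pi_{2l}$. The first is $\Pi_l$ if $l$ is odd. If $l$ is even, it is a translation cover of a multiple of $\Pi_l$ through $(u,y)\mapsto(u^2,uy)$. In every case, a multiple of $(X_{\tau_0},\omega_{\tau_0})$ is a translation cover of some $\Pi_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $[K:\Q]\ge3$, there are two embeddings $\sigma\ne\mathrm{id}$, and Theorem~\ref{thm:two} applies to the corresponding $\W_\sigma$. A curve generated by a translation cover of $\Pi_k$ has trace field of degree $\varphi(k)/2$. This proves both directions. If $C$ is geometrically primitive, the cover has degree one. Then $\Pi_k$ has genus $g$, so $k\in\{2g+1,4g,4g+2\}$.
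\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:algprim}]
An algebraically primitive curve is geometrically primitive and has $[K:\Q]=g\ge3$. By Theorem~\ref{thm:main}, these curves are exactly those generated by $\Pi_k$ with $k\in\{2g+1,4g,4g+2\}$ and $\varphi(k)=2g$. For $k=2g+1$ and $k=4g+2$, this says that $2g+1$ is prime. For $k=4g$, it says that $g$ is a power of two.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:H4}]
Let $C$ be a non-arithmetic curve in $\OM_3(4)^{\hyp}$. If $K$ is cubic, the hypothesis of Theorem~\ref{thm:two} holds as before. If $K$ is quadratic, then $\mathbb M$ has rank two, and it is admissible because $\omega$ has only one zero. So the hypothesis holds for $\W_\sigma$ and $\mathbb M$.

In both cases $C$ is generated by a translation cover of some $\Pi_k$, which has genus at least two since $K\ne\Q$. A map from genus three to genus two is an unramified double cover, and a form pulled back by it cannot have a single zero. Hence the cover has degree one, and $k=7$ or $k=12$. Both surfaces generate non-arithmetic curves in $\OM_3(4)^{\hyp}$, and their trace fields are different.
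\end{proof}

\begin{thebibliography}{Mol06b}

\bibitem[Ap18]{Ap18} P.~Apisa, \emph{$\mathrm{GL}_2\R$ orbit closures in hyperelliptic components of strata}, Duke Math. J. \textbf{167} (2018).

\bibitem[Ap19]{Ap19} P.~Apisa, \emph{Rank one orbit closures in $\mathcal H^{hyp}(g-1,g-1)$}, Geom. Funct. Anal. \textbf{29} (2019).

\bibitem[BHM]{BHM} M.~Bainbridge, P.~Habegger and M.~M\"oller, \emph{Teichm\"uller curves in genus three and just likely intersections in $\mathbf G_m^n\times\mathbf G_a^n$}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{124} (2016).

\bibitem[BM]{BM} M.~Bainbridge and M.~M\"oller, \emph{The Deligne--Mumford compactification of the real multiplication locus and Teichm\"uller curves in genus 3}, Acta Math. \textbf{208} (2012); numbering as in arXiv:0911.4677.

\bibitem[BoM]{BoM} I.~Bouw and M.~M\"oller, \emph{Teichm\"uller curves, triangle groups, and Lyapunov exponents}, Ann. of Math. \textbf{172} (2010).

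\bibitem[Cal]{Cal} K.~Calta, \emph{Veech surfaces and complete periodicity in genus two}, J. Amer. Math. Soc. \textbf{17} (2004).

\bibitem[EFW]{EFW} A.~Eskin, S.~Filip and A.~Wright, \emph{The algebraic hull of the Kontsevich--Zorich cocycle}, Ann. of Math. \textbf{188} (2018).

\bibitem[KS]{KS} R.~Kenyon and J.~Smillie, \emph{Billiards on rational-angled triangles}, Comment. Math. Helv. \textbf{75} (2000).

\bibitem[Lee1]{Lee1} M.~Lee, \emph{Complete classification of algebraically primitive Teichm\"uller curves in $\OM_g(g-1,g-1)^{\hyp}$}, arXiv:2609.24587.

\bibitem[Lee2]{Lee2} M.~Lee, \emph{Algebraically primitive Teichm\"uller curves in $\OM_g(2g-2)^{\hyp}$}, arXiv:2609.26903.

\bibitem[Loc]{Loc} P.~Lochak, \emph{On arithmetic curves in the moduli spaces of curves}, J. Inst. Math. Jussieu \textbf{4} (2005).

\bibitem[Man]{Man} Yu.~I.~Manin, \emph{Rational points on algebraic curves over function fields}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{27} (1963).

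\bibitem[MW]{MW} C.~Matheus and A.~Wright, \emph{Hodge--Teichm\"uller planes and finiteness results for Teichm\"uller curves}, Duke Math. J. \textbf{164} (2015).

\bibitem[McM03]{McM03} C.~McMullen, \emph{Billiards and Teichm\"uller curves on Hilbert modular surfaces}, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem[McM05]{McM05} C.~McMullen, \emph{Teichm\"uller curves in genus two: discriminant and spin}, Math. Ann. \textbf{333} (2005).

\bibitem[McM06]{McM06} C.~McMullen, \emph{Teichm\"uller curves in genus two: torsion divisors and ratios of sines}, Invent. Math. \textbf{165} (2006).

\bibitem[Mol06a]{Mol06a} M.~M\"oller, \emph{Variations of Hodge structures of a Teichm\"uller curve}, J. Amer. Math. Soc. \textbf{19} (2006).

\bibitem[Mol06b]{Mol06b} M.~M\"oller, \emph{Periodic points on Veech surfaces and the Mordell--Weil group over a Teichm\"uller curve}, Invent. Math. \textbf{165} (2006).

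\bibitem[Mol08]{Mol08} M.~M\"oller, \emph{Finiteness results for Teichm\"uller curves}, Ann. Inst. Fourier \textbf{58} (2008).

\bibitem[NW]{NW} D.-M.~Nguyen and A.~Wright, \emph{Non-Veech surfaces in $\mathcal H^{\hyp}(4)$ are generic}, Geom. Funct. Anal. \textbf{24} (2014).

\bibitem[Vee89]{Vee89} W.~Veech, \emph{Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards}, Invent. Math. \textbf{97} (1989).

\bibitem[Vee92]{Vee92} W.~Veech, \emph{The billiard in a regular polygon}, Geom. Funct. Anal. \textbf{2} (1992).

\bibitem[Win]{Win} K.~Winsor, \emph{Uniqueness of the Veech 14-gon}, arXiv:2210.09702.

\bibitem[YZ]{YZ} F.~Yu and K.~Zuo, \emph{Weierstrass filtration on Teichm\"uller curves and Lyapunov exponents}, J. Mod. Dyn. \textbf{7} (2013).

\end{thebibliography}
\end{document}
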